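# One particle controls the interchange process: comparison, entropy, mixing and cutoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Dirichlet form inequality between two random walks on weighted graphs lifts to the corresponding interchange processes, with a loss of at most a factor 132. The reason is that, for any function $f$ on the symmetric group, the distance $\|f-\tau_{xy}f\|$ between vertices $x$ and $y$ is Euclidean up to a universal distortion. We deduce four results.

- On every weighted graph, the log-Sobolev and entropy constants of the interchange process are within a universal factor of those of one particle.
- Oliveira's mixing conjecture holds for every graph and every number of labelled particles.
- The interchange process has cutoff under a weak one-particle condition, which holds on boxes and tori of all dimensions and on the hypercube.
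- Caputo's spectral gap conjecture holds up to a universal factor on every hypergraph.

## 1. Results and previous work

Let $V$ be a set of $n\ge2$ vertices. A *weight* is a symmetric array $c=(c_{xy})$ of nonnegative numbers, whose diagonal plays no role. Let $\Omega$ be the set of bijections $\sigma:V\to[n]$, where $\sigma_x$ is the label at $x$. Put $\tau_{xy}f(\sigma)=f(\sigma\circ(x\,y))$, and define

$$L_cg(x)=\sum_y c_{xy}\big(g(x)-g(y)\big),\qquad \Delta_c=\sum_{x<y}c_{xy}(I-\tau_{xy}).$$

Then $-L_c$ generates the random walk and $-\Delta_c$ generates the interchange process. Write $\mathrm{IP}(k)$ for the process of positions of the first $k$ labels, and $\mathrm{RW}(k)$ for $k$ independent walks. Worst-case total variation mixing times are denoted $t_{\rm mix}(\varepsilon)$.

Norms refer to counting measure unless stated otherwise, and $\preceq$ is the order of quadratic forms. The letter $C$ denotes universal constants. For $g\ge0$ on a finite set $X$, with average $\bar g$, let $\operatorname{Ent}_X(g)=\sum_x g(x)\log(g(x)/\bar g)$. The log-Sobolev constant of a Laplacian $A$ on $X$ is the largest $b$ such that $b\operatorname{Ent}_X(g^2)\le\langle g,Ag\rangle$ for all $g$.

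Except in Theorem 1, we assume that $c$ is connected. We write $\gamma$ and $\beta$ for the spectral gap and log-Sobolev constant of $L_c$, and $\beta^{\rm IP}$ for the log-Sobolev constant of $\Delta_c$.

Caputo, Liggett and Richthammer [CLR] proved Aldous' conjecture that $\Delta_c$ has gap $\gamma$. We show that one particle controls much more than the gap.

### Comparison

**Theorem 1.** *For any weights $c,c'$ on $V$, if $L_{c'}\preceq L_c$ then $\Delta_{c'}\preceq132\,\Delta_c$.*

Even the case $c'\equiv\gamma/n$, comparison with the complete graph, was open. Alon and Kozma [AK] proved a version involving the mixing time of the walk in place of $1/\gamma$. Hermon and Salez [HS] treated products of graphs of fixed size. Building on Hermon, Kozma and Salez [HKS], Alon [A] obtained this case on the irreducible representations whose first row has length at least $n/2$.

The constant cannot be 1. If $c$ is the 4-cycle and $c'\equiv\frac12$, then $L_{c'}\preceq L_c$. On the representation $(2,2)$, however, $\Delta_{c'}=3$ while $\Delta_c$ has the eigenvalue 2.

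### Entropy

**Theorem 2.** *For every connected weight, $\beta/C\le\beta^{\rm IP}\le\beta$.*

Bristiel and Caputo [BC] introduced entropy constants $\kappa[\alpha]$ for one particle and $\kappa[\alpha,\mathcal S_n]$ for permutations, and asked when they agree. On graphs, they showed that each lies between $2\log2$ and $2$ times the corresponding log-Sobolev constant. Theorem 2 therefore gives

$$\kappa[\alpha]/C\le\kappa[\alpha,\mathcal S_n]\le\kappa[\alpha]\qquad\text{on every weighted graph.}$$

Such an equivalence was known in special geometries, including the complete graph [LY, BC] and the star [BC]. See also [Sh] for shuffles of the lines of an array. Theorem 2 does not follow from comparison with the complete graph, which gives at best $\beta^{\rm IP}\ge\gamma/(C\log n)$.

### Mixing

**Theorem 3.** *(a) Let $t_\infty$ be the first time at which $|n!\,e^{-t\Delta_c}(\sigma,\sigma')-1|\le\frac14$ for all $\sigma,\sigma'$. Then*

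$$\gamma^{-1}\log n\le t_\infty\le264\,\gamma^{-1}\log(5n^2).$$

*(b) For all $1\le k\le n$ and $0<\varepsilon\le\frac14$,*

$$t_{\rm mix}^{\mathrm{IP}(k)}(\varepsilon)\le C\,t_{\rm mix}^{\mathrm{RW}(k)}(\varepsilon).$$

This proves Oliveira's conjecture [O] in both of its usual forms: the bound $t^{\mathrm{IP}(n)}_{\rm mix}\le C\gamma^{-1}\log n$ (see [HS, Conjecture 1] and [A, Conjecture 1.6]), and the comparison with $k$ independent walkers. Part (b) applies to the exclusion process by projection.

The best general bounds were $C\gamma^{-1}\log^2n$ for the interchange process and $C\gamma^{-1}\log n$ for the exclusion process [A]. Hermon and Pymar [HP1, HP2] compared these processes with independent walkers under additional assumptions.

### Cutoff

Every connected weight satisfies $\gamma/(C\log n)\le\beta\le\gamma/2$ [DSC]. Cutoff holds as soon as $\beta$ is of larger order than this lower bound.

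**Theorem 4.** *Along any sequence of connected weights with $\beta\gamma^{-1}\log n\to\infty$, and for every $\varepsilon\in(0,1)$,*

$$t_{\rm mix}^{\mathrm{IP}(n)}(\varepsilon)=(1+o(1))\,\frac{\log n}{2\gamma}.$$

Paths and cycles have $\beta\ge\gamma/C$, and both constants are unchanged by Cartesian powers [DSC]. Hence, on the box $\{1,\dots,\ell\}^d$ with unit rates,

$$t_{\rm mix}^{\mathrm{IP}(n)}(\varepsilon)\sim\frac{d\log\ell}{4(1-\cos(\pi/\ell))}\qquad\text{whenever }\ell^d\to\infty.$$

On the torus $\mathbb Z_\ell^d$ with $\ell\ge3$, replace $\pi/\ell$ by $2\pi/\ell$. On the hypercube the cutoff time is $d\log2/4$. The hypothesis is stable under bounded changes of the rates, so it also covers arbitrary uniformly elliptic conductances on these graphs.

Among lattices, cutoff for the interchange process was known in dimension one: on the path [La], the cycle [D], and inhomogeneous paths [TY]. For the exclusion process it was recently proved on tori of fixed dimension [Ch, HKS]. The hypercube was left open in [HKS] even for exclusion.

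### Hypergraphs

Given rates $\alpha_A\ge0$ for $A\subset V$, the block shuffle has Laplacian $\sum_A\alpha_A(I-\mu_A)$, where $\mu_A$ averages over the permutations of $A$. A single label performs the walk with weight $c_{xy}=\sum_{A\ni x,y}\alpha_A/|A|$.

**Theorem 5.** *The spectral gap of every block shuffle lies in $[\gamma/264,\gamma]$.*

Caputo conjectured that it equals $\gamma$. This is known for graphs [CLR], for mean-field rates [BC], and for some further families [AKP].

We do not prove that exact equality. We also do not prove a version of Theorem 2 for unbounded blocks, or cutoff on bounded-degree expanders.

### Standard tools

We write $P_t=e^{-tL_c}$ and use the following two facts.

**Hypercontractivity** [DSC, Theorem 3.5]. If $A$ has log-Sobolev constant $b$, then $e^{-tA/2}$ is a contraction from $L^{1+e^{-2bt}}$ to $L^2$ of the uniform probability on $X$. Applied to an indicator, this gives

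$$\langle\mathbf 1_S,e^{-tA}\mathbf 1_S\rangle\le|S|\,(|S|/|X|)^{\tanh(bt)}.\tag{1}$$

**Negative correlation** [Li, Chapter VIII, Theorem 1.1 and Proposition 1.7]. Start the interchange process from a deterministic state, and let $\eta_t$ be the set of positions of a fixed set of labels. Then, for all $Y\subset V$,

$$\mathbb P(Y\subset\eta_t)\le\prod_{y\in Y}\mathbb P(y\in\eta_t).\tag{2}$$

## 2. Transposition distances are almost Euclidean

Fix $f:\Omega\to\mathbb R$ and set $\rho(x,y)=\|f-\tau_{xy}f\|$, with $\rho(x,x)=0$. Then

$$2\langle f,\Delta_cf\rangle=\sum_{x<y}c_{xy}\,\rho(x,y)^2.\tag{3}$$

The function $\rho$ is a pseudometric. To check the triangle inequality on three vertices, decompose $\mathbb R^\Omega$ orthogonally into irreducible representations of their permutation group. On a trivial or sign component, the three distances are equal. On a standard component they have the form $\sqrt2\,|g(x)-g(y)|$. Finally, an $\ell^2$ sum of pseudometrics is a pseudometric.

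All our results rest on the following statement.

**Theorem 6.** *There is a map $\Phi$ from $V$ to a Euclidean space such that, for all $x,y$,*

$$\rho(x,y)^2\le\|\Phi(x)-\Phi(y)\|^2\le132\,\rho(x,y)^2.$$

In the language of quantum information, we view $f$ as a state. We send $x$ to the square root of the reduced density matrix on $x$ together with a set of reference vertices.

Matrix norms below are Hilbert–Schmidt norms. We need an inequality of Araki and Yamagami [AY].

**Lemma 7.** *For real matrices $A,B$ of the same shape,*
$$\|(AA^{\mathsf T})^{1/2}-(BB^{\mathsf T})^{1/2}\|\le\sqrt2\,\|A-B\|.$$

*Proof.* Let $X,Y$ be symmetric, with orthonormal eigenbases $(u_i),(v_j)$ and eigenvalues $(a_i),(b_j)$. Then

$$\big\||X|-|Y|\big\|^2=\sum_{i,j}(|a_i|-|b_j|)^2\langle u_i,v_j\rangle^2\le\sum_{i,j}(a_i-b_j)^2\langle u_i,v_j\rangle^2=\|X-Y\|^2.$$

Apply this to $X=\begin{pmatrix}0&A\\A^{\mathsf T}&0\end{pmatrix}$ and the analogous matrix $Y$ built from $B$. The upper left block of $|X|$ is $(AA^{\mathsf T})^{1/2}$. ∎

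Let $V=R\sqcup U$ be a partition. Extend $f$ by zero to $[n]^V$. For $x\in U$, arrange the values of $f$ in a matrix $M_x(f)$, with rows indexed by $(\sigma_R,\sigma_x)\in[n]^R\times[n]$ and columns indexed by $\sigma_{U\setminus\{x\}}$. The row index set does not depend on $x$. Directly from the definition, for $x,y\in U$,

$$M_y(f)\text{ and }M_x(\tau_{xy}f)\text{ agree up to a relabelling of the columns.}\tag{4}$$

**Lemma 8.** *Let $Q_x=(M_x(f)M_x(f)^{\mathsf T})^{1/2}$. For all $x,y\in U$ and $z\in R$,*

$$\tfrac12\,|\rho(x,z)-\rho(y,z)|\le\|Q_x-Q_y\|\le\sqrt2\,\rho(x,y).$$

*Proof.* Relabelling the columns of a matrix $M$ does not change $MM^{\mathsf T}$. Since $\|M_x(f)-M_x(\tau_{xy}f)\|=\rho(x,y)$, the upper bound follows from (4) and Lemma 7.

Let $\Pi_z$ be the permutation matrix on $[n]^R\times[n]$ that exchanges coordinate $z$ with the last coordinate. For every $x\in U$ we have $\Pi_zM_x(f)=M_x(\tau_{xz}f)$. Therefore

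$$\rho(x,z)=\|(I-\Pi_z)M_x(f)\|=\|(I-\Pi_z)Q_x\|,$$

where the second equality holds because $Q_x^2=M_x(f)M_x(f)^{\mathsf T}$. The operator norm of $I-\Pi_z$ is at most 2, which gives the lower bound. ∎

*Proof of Theorem 6.* Let $r(x)=\min_{y\ne x}\rho(x,y)$, and take a minimum spanning tree of $V$ for the lengths $\rho$. Every $x$ has a tree neighbour $x'$ with $\rho(x,x')=r(x)$. Otherwise we could join $x$ to a nearest point and delete the other edge at $x$ in the resulting cycle, obtaining a shorter tree.

Let $V=R\sqcup U$ be the bipartition of this tree. Of the two points $x$ and $x'$, call $\bar x$ the one in $U$ and $\hat x$ the one in $R$.

Fix $x\ne y$ and let $q=\|Q_{\bar x}-Q_{\bar y}\|$. Since $r(x),r(y)\le\rho(x,y)$, Lemma 8 gives

$$q\le\sqrt2\,\big(\rho(x,y)+r(x)+r(y)\big)\le3\sqrt2\,\rho(x,y).\tag{5}$$

With $z=\hat x$, it also gives

$$2q\ge\rho(\bar y,\hat x)-\rho(\bar x,\hat x)\ge\rho(x,y)-r(y)-2r(x).$$

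Averaging this with the same inequality for $x$ and $y$ exchanged, we get

$$\rho(x,y)\le2q+\tfrac32r(x)+\tfrac32r(y).\tag{6}$$

Define $\Phi_0(x)=(Q_{\bar x},\sqrt3\,r(x)e_x)$, where $(e_x)$ is the standard basis of $\mathbb R^V$. Then

$$N:=\|\Phi_0(x)-\Phi_0(y)\|^2=q^2+3r(x)^2+3r(y)^2.$$

By (5), $N\le24\rho(x,y)^2$. By (6) and Cauchy–Schwarz, $\rho(x,y)^2\le(4+\frac34+\frac34)N=\frac{11}2N$. Take $\Phi=\sqrt{11/2}\,\Phi_0$. ∎

*Proof of Theorem 1.* Apply $L_{c'}\preceq L_c$ to each coordinate of $\Phi$:

$$\sum_{x<y}c'_{xy}\rho(x,y)^2\le\sum_{x<y}c'_{xy}\|\Phi(x)-\Phi(y)\|^2\le\sum_{x<y}c_{xy}\|\Phi(x)-\Phi(y)\|^2\le132\sum_{x<y}c_{xy}\rho(x,y)^2.$$

Conclude by (3). ∎

## 3. Entropy: proof of Theorem 2

The bound $\beta^{\rm IP}\le\beta$ follows by testing on functions of the position of one label.

For the other bound it suffices to consider $f\ge0$ with $\|f\|=1$. Let $\sigma$ have law $f^2$, let $H$ denote Shannon entropy, and put $\mathcal E=\sum_{x<y}c_{xy}\rho(x,y)^2$. By (3), we must prove

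$$\operatorname{Ent}_\Omega(f^2)=\log n!-H(\sigma)\le C\mathcal E/\beta.$$

For nonempty $U\subset V$, set

$$\mathcal I(U)=\sum_{x\in U}\big[\log|U|-H(\sigma_x\mid\sigma_{V\setminus U})\big].$$

Let $U_m$ be a uniformly random $m$-subset of $V$. Revealing the vertices in a uniformly random order and using the chain rule gives

$$\log n!-H(\sigma)=\sum_{m=1}^n\frac1m\,\mathbb E\,\mathcal I(U_m).$$

Since $\sum_{m\le n}(mn)^{-1/2}\le2$, it is enough to show

$$\mathbb E\,\mathcal I(U_m)\le C\sqrt{m/n}\;\mathcal E/\beta.\tag{7}$$

**Step 1: reduction to functions of one particle.** Fix $U$ and let $R=V\setminus U$. For $x\in U$ and $\omega\in[n]^R\times[n]$, put

$$v_x(\omega)=\mathbb P\big((\sigma_R,\sigma_x)=\omega\big)^{1/2}.$$

Write $\omega=(\zeta,a)$. The sum $\sum_{x\in U}v_x(\omega)^2$ equals $\mathbb P(\sigma_R=\zeta)$ if the label $a$ does not occur in $\zeta$, and is zero otherwise. Hence

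$$\mathcal I(U)=\sum_\omega\operatorname{Ent}_U\big(v_\cdot(\omega)^2\big).\tag{8}$$

The number $v_x(\omega)$ is the norm of row $\omega$ of $M_x(f)$. By (4) and Theorem 6,

$$\|v_x-v_y\|\le\rho(x,y)\le\|\Phi(x)-\Phi(y)\|\qquad(x,y\in U).$$

Kirszbraun's theorem [K] states that a 1-Lipschitz map from a subset of a Euclidean space into a Euclidean space has a 1-Lipschitz extension to the whole space. Applying it to $\Phi(x)\mapsto v_x$, we can define $v_x$ for all $x\in V$ so that

$$\|v_x-v_y\|^2\le132\,\rho(x,y)^2\qquad(x,y\in V).\tag{9}$$

**Step 2: a Lipschitz entropy density.** Let $\psi(s)=(s^2\log s^2-s^2+1)^{1/2}$ for $s\ge0$. Put $a_\omega=\frac1n\sum_{x\in V}v_x(\omega)^2$, discard those $\omega$ with $a_\omega=0$, and define

$$F(x)=\Big(\sum_\omega a_\omega\,\psi\big(|v_x(\omega)|/\sqrt{a_\omega}\big)^2\Big)^{1/2}.$$

For every function $g$ and every $a>0$,

$$\operatorname{Ent}_U(g^2)\le\sum_{x\in U}\big[g(x)^2\log(g(x)^2/a)-g(x)^2+a\big],$$

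with equality when $a$ is the average of $g^2$ on $U$. Thus (8) gives

$$\mathcal I(U)\le\sum_{x\in U}F(x)^2.\tag{10}$$

The one-particle log-Sobolev inequality and (9) give

$$\|F\|^2=\sum_\omega\operatorname{Ent}_V\big(v_\cdot(\omega)^2\big)\le132\,\mathcal E/\beta.\tag{11}$$

For $s\neq0,1$ we have $\psi'(s)^2=4s^2(\log s)^2/\psi(s)^2$. This tends to $0$ at $0$ and to $2$ at $1$, and is asymptotic to $2\log s$ at infinity. So $\psi$ is $C\sqrt{\log n}$-Lipschitz on $[0,\sqrt n]$. All its arguments in the definition of $F$ lie in this interval. By (9), there is a universal $C_1$ such that

$$|F(x)-F(y)|^2\le C_1\log n\;\rho(x,y)^2.\tag{12}$$

The function $F$ depends on $U$, but the bounds (11) and (12) do not. We now show that these bounds prevent $F^2$ from concentrating on a random set.

**Step 3: a Green function estimate.** Let $s=1/(\beta\log n)$ and $K=P_s$. Define

$$w_x=\sum_{j\ge0}\big(K^j\delta_x-\tfrac1n\mathbf 1\big).$$

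We claim that $\|w_x\|\le C$. By (1), and since $\tanh(2u)\ge u/2$ on $[0,1]$,

$$\|P_t\delta_x-\tfrac1n\mathbf 1\|\le P_{2t}(x,x)^{1/2}\le n^{-\beta t/4}\qquad(0\le t\le1/\beta).$$

The terms with $j\le\log n$ therefore have norm at most $e^{-j/4}$. After time $1/\beta$ the norm decays at rate at least $\gamma\ge2\beta$. The remaining terms thus have norm at most $n^{-1/4}e^{-2(j-\log n)/\log n}$, and these bounds sum to at most $n^{-1/4}(1+\frac12\log n)$. This proves the claim.

Now let $U=U_m$ be random, and set $p=m/n$ and $Z(x)=\langle w_x,\mathbf 1_U\rangle$. Then $(I-K)Z=\mathbf 1_U-p\mathbf 1$. Since $w_x$ has zero sum,

$$\mathbb E\,Z(x)^2=\frac{m(n-m)}{n(n-1)}\,\|w_x\|^2\le Cp.\tag{13}$$

**Step 4: conclusion.** Define $G\ge0$ by

$$G(x)^2=C_1\log n\sum_yK(x,y)\rho(x,y)^2.$$

This function does not depend on $U$. Regarded as a weight, $K$ satisfies $L_K=I-P_s\preceq sL_c$. Theorem 1 therefore gives

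$$\|G\|^2\le C\,s\,\mathcal E\log n=C\mathcal E/\beta.\tag{14}$$

We have $|F(x)^2-F(y)^2|\le2F(x)|F(x)-F(y)|+|F(x)-F(y)|^2$. Averaging over $y$ with respect to $K(x,\cdot)$ and using (12), we find that $|(I-K)(F^2)|\le2FG+G^2$ pointwise. Consequently

$$\sum_{x\in U}F(x)^2=p\|F\|^2+\langle Z,(I-K)(F^2)\rangle\le p\|F\|^2+\|ZG\|\,\big(2\|F\|+\|G\|\big).$$

Since $G$ is deterministic, (13) yields $\mathbb E\|ZG\|\le C\sqrt p\,\|G\|$. Together with (10), (11) and (14), this proves (7), and hence Theorem 2. ∎

## 4. Spectral consequences

We recall some representation theory of the symmetric group; see [Sa, DS]. The operator $\Delta_c$ acts in every representation. Theorem 1 holds in each of them, because $\mathbb R^\Omega$ is the regular representation.

The *level* of the irreducible representation $S^\lambda$ is the number of boxes of $\lambda$ below the first row. Let $\Omega_k\subset V^k$ be the set of injective $k$-tuples, which is the state space of $\mathrm{IP}(k)$. Let $\mathcal H_j$ be the sum of the level-$j$ isotypic components of $\mathbb R^{\Omega_j}$.

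By the branching rule, the multiplicity of $S^\lambda$ in $\mathbb R^{\Omega_k}$ is the number of standard tableaux of skew shape $\lambda/(n-k)$. Suppose that $\lambda$ has level $j$. This multiplicity is zero if $j>k$. Otherwise it is at most $\binom kj$ times the number of standard tableaux of shape $(\lambda_2,\lambda_3,\dots)$, with equality if $j=k$. Two facts follow.

**(R1)** The level-$j$ part of $\mathbb R^{\Omega_k}$ embeds in a direct sum of $\binom kj$ copies of $\mathcal H_j$.

**(R2)** Every $h\in\mathcal H_j$, extended by zero to $V^j$, has zero sum in each coordinate. Indeed, summing out a coordinate is an equivariant map into $\mathbb R^{\Omega_{j-1}}$, which has no level-$j$ part.

We also need the following.

**(R3)** On an irreducible representation of level $j$ of the symmetric group on $m$ points, $\frac1m\sum_{x<y}(I-\tau_{xy})$ is a scalar in $[j/2,\,j]$.

To see this, recall that $\sum_{x<y}\tau_{xy}$ acts as the sum of the contents (column minus row) of the boxes of $\lambda$. This sum is at most $\sum_i\binom{\lambda_i}2\le m(m-j-1)/2=\binom m2-mj/2$. It is at least its value for the hook, which is $\binom{m-j}2-\binom{j+1}2=\binom m2-mj$.

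The constant weight $c'\equiv\gamma/n$ satisfies $L_{c'}\preceq L_c$. Theorem 1 and (R3) therefore give

$$\Delta_c\succeq\frac{\gamma j}{264}\quad\text{on every irreducible representation of level }j.\tag{15}$$

*Proof of Theorem 5.* The upper bound follows by testing on functions of one label.

For the lower bound, fix $S^\lambda$ of level $j\ge1$, and restrict it to the permutations of a block $A$ with $|A|\ge2$. Each irreducible component has a diagram contained in $\lambda$, and so has level at most $j$. The operator $I-\mu_A$ vanishes on the trivial components and is the identity on the others. By (R3),

$$\frac1{|A|}\sum_{\substack{x<y\\x,y\in A}}(I-\tau_{xy})\preceq j\,(I-\mu_A)\quad\text{on }S^\lambda.$$

Multiply by $\alpha_A$, sum over $A$, and use (15). This gives $\sum_A\alpha_A(I-\mu_A)\succeq\Delta_c/j\succeq\gamma/264$ on $S^\lambda$. ∎

*Proof of Theorem 3(a).* Let $\Theta(t)=\operatorname{tr}(e^{-t\Delta_c}\mid\mathbb R^\Omega)-1$, and let $d(t)$ be the total variation distance of $\mathrm{IP}(n)$ from equilibrium. The matrix with entries $n!\,e^{-t\Delta_c}(\sigma,\sigma')-1$ is positive semidefinite, with constant diagonal $\Theta(t)$. Hence, using Cauchy–Schwarz,

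$$\max_{\sigma,\sigma'}|n!\,e^{-t\Delta_c}(\sigma,\sigma')-1|=\Theta(t),\qquad4d(t)^2\le\Theta(2t).\tag{16}$$

By (R1), (15) and $\dim\mathcal H_j\le n^j$,

$$\Theta(t)\le\sum_{j=1}^{n-1}\binom nj\operatorname{tr}(e^{-t\Delta_c}\mid\mathcal H_j)\le\sum_{j\ge1}\big(n^2e^{-\gamma t/264}\big)^j.\tag{17}$$

This is at most $\frac14$ at $t=264\gamma^{-1}\log(5n^2)$. Conversely, $\mathbb R^\Omega$ contains $n-1$ copies of the standard representation. So $\Theta(t)\ge(n-1)e^{-\gamma t}$, which gives the lower bound. ∎

## 5. Any number of particles: proof of Theorem 3(b)

Let $T=t^{\mathrm{RW}(k)}_{\rm mix}(\varepsilon)$ and $\theta=\varepsilon/k\le\frac14$. Let $d_1(t)$ be the worst-case distance of one walk from equilibrium, and put $\bar d(t)=\max_{x,y}\|P_t(x,\cdot)-P_t(y,\cdot)\|_{\rm TV}$. Recall that $\bar d$ is submultiplicative, that $d_1\le\bar d\le2d_1$, and that $e^{-\gamma t}\le\bar d(t)$.

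The Hellinger affinity of two laws at total variation distance $\delta$ lies in $[1-\delta,\sqrt{1-\delta^2}]$, and it is multiplicative under products. Starting all $k$ walkers from a worst vertex gives $1-\varepsilon\le(1-d_1(T)^2)^{k/2}$. Hence $d_1(T)^2\le3\theta$. Since also $d_1(T)\le\frac14$,

$$e^{-6\gamma T}\le\bar d(6T)\le(2d_1(T))^6\le\theta.\tag{18}$$

Set $t_0=6\cdot264\,T$. By (15) and (18), $e^{-t_0\Delta_c}$ has norm at most $\theta^j$ at level $j$.

Suppose first that $n\le\theta^{-2}$. Then (16) and (17) give $4d(3t_0)^2\le\sum_{j\ge1}\theta^{2j}\le2\theta^2$. Since $\mathrm{IP}(k)$ is a projection of $\mathrm{IP}(n)$, we are done.

From now on, assume $n>\theta^{-2}\ge16k^2$. For the rest of this section, norms and expectations refer to the uniform probability measure on injective tuples $\xi$.

**Step 1: the density has bounded marginals.** Start $\mathrm{IP}(k)$ from $(x_1,\dots,x_k)$, and put

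$$q(y)=\sum_{i=1}^kP_{12T}(x_i,y),\qquad B=\{y:q(y)>2k/n\}.$$

By (18), the probability that some particle is in $B$ at time $12T$ is at most

$$\sum_{y\in B}q(y)\le2\sum_{y\in B}\big(q(y)-k/n\big)\le2k\theta^2\le\varepsilon/2.$$

Let $g$ be the density of the process at time $12T$, multiplied by the indicator that no particle is in $B$. For $J\subset[k]$ with $|J|=j$, inequality (2) gives $\mathbb E[g\mid\xi_J]\le n^j(2k/n)^j$. As $\mathbb Eg\le1$,

$$\|\mathbb E[g\mid\xi_J]\|^2\le(2k)^j.\tag{19}$$

**Step 2: different sets of labels are almost orthogonal.** Let $h\in\mathcal H_j$, and let $J,J'$ be $j$-subsets of $[k]$ with $|J\setminus J'|=r\ge1$. Condition on $\xi_{J'}$, and let $Y$ be the set of its entries.

The conditional expectation of $h(\xi_J)$ is obtained by summing its $r$ free coordinates over $V\setminus Y$ and dividing by $r!\binom{n-j}r$. By (R2), this sum equals $(-1)^r$ times the sum over $Y^r$. In the latter sum, only the $r!$ orderings of $\xi_{J'\setminus J}$ contribute, and each of these terms has norm $\|h\|$. Thus

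$$\|\mathbb E[h(\xi_J)\mid\xi_{J'}]\|\le\binom{n-j}r^{-1}\|h\|.$$

For fixed $J$, the sum of these coefficients over all $J'\ne J$ is

$$\sum_{r=1}^{j}\binom jr\binom{k-j}r\binom{n-j}r^{-1}\le\sum_{r\ge1}(k^2/n)^r\le\tfrac12.$$

Therefore, for any family $h_J\in\mathcal H_j$,

$$\Big\|\sum_{|J|=j}h_J(\xi_J)\Big\|^2\ge\frac12\sum_{|J|=j}\|h_J\|^2.\tag{20}$$

In particular, these $\binom kj$ copies of $\mathcal H_j$ are linearly independent. By (R1), they span the level-$j$ part of $\mathbb R^{\Omega_k}$.

**Step 3: conclusion.** Write the level-$j$ component of $g$ as $g_j=\sum_Jh_J(\xi_J)$. By (19) and (20),

$$\|g_j\|^2=\langle g,g_j\rangle\le(2k)^{j/2}\sum_J\|h_J\|\le(2k)^{j/2}\sqrt{2k^j}\,\|g_j\|.$$

So $\|g_j\|^2\le2(2k^2)^j\le\theta^{-2j}$ for $j\ge1$, and

$$\|e^{-3t_0\Delta_c}g-\mathbb Eg\|^2\le\sum_{j\ge1}\theta^{6j}\theta^{-2j}\le2\theta^4.$$

The mass discarded in Step 1 is at most $\varepsilon/2$. The total variation distance at time $12T+3t_0$ is therefore at most $\theta^2+\varepsilon/2\le\varepsilon$. ∎

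## 6. Cutoff: proof of Theorem 4

Rescale time so that $\gamma=1$. Then $\beta\le\frac12$ and $\beta\log n\to\infty$. Put $u=\sqrt{(\log n)/\beta}$, so that

$$u=o(\log n),\qquad\beta u\to\infty.$$

Let $\gamma_j$ be the least eigenvalue of $\Delta_c$ on $\mathcal H_j$. At low levels we sharpen (15) by the heat kernel argument of [HKS] and [A], combined with (1).

**Lemma 9.** *For every $s>0$ and $1\le j\le n-1$,*
$$\gamma_j\ge\frac js\Big(1-e^{-s}-(j/n)^{\tanh(\beta s)}\Big).$$

*Proof.* We first recall why $\Delta_{P_s}\preceq s\Delta_c$, which is [HKS, Proposition 3]. The octopus inequality [CLR, Theorem 2.3] states that, for nonnegative numbers $(b_y)_{y\ne x}$,

$$\sum_{\substack{y<z\\y,z\ne x}}b_yb_z\,\rho(y,z)^2\le\Big(\sum_{y\ne x}b_y\Big)\sum_{y\ne x}b_y\,\rho(x,y)^2.$$

For a symmetric stochastic matrix $K$, take $b_y=K(x,y)$ and add the pairs containing $x$. This gives

$$\sum_{y<z}K(x,y)K(x,z)\rho(y,z)^2\le\sum_yK(x,y)\rho(x,y)^2.$$

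Summing over $x$ yields $\Delta_{K^2}\preceq2\Delta_K$. Hence $\Delta_{P_s}\preceq2^i\Delta_{P_{s/2^i}}$, and the right side tends to $s\Delta_c$ as $i\to\infty$.

Now let $K=P_s$, and let $h\in\mathcal H_j$, extended by zero to $V^j$. Write $K_i$ for $K$ acting on coordinate $i$. In $\langle h,\Delta_Kh\rangle$, drop the nonnegative terms in which two of the $j$ particles are exchanged. The remaining terms are the jumps to vacant sites, and we obtain

$$\langle h,\Delta_Kh\rangle\ge\sum_{i=1}^j\langle h,(I-K_i)h\rangle-\sum_{\xi\in\Omega_j}h(\xi)^2\sum_{i\ne i'}K(\xi_i,\xi_{i'}).$$

By (R2), the first sum is at least $j(1-e^{-s})\|h\|^2$. By (1) with $S=\{\xi_1,\dots,\xi_j\}$, the innermost sum is at most $j(j/n)^{\tanh(\beta s)}$. ∎

**Upper bound.** By projection and Theorem 2, every $\mathrm{IP}(j)$ has log-Sobolev constant at least $\beta/C$. Applying (1) to singletons of $\Omega_j$ gives

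$$\operatorname{tr}(e^{-u\Delta_c}\mid\mathcal H_j)\le|\Omega_j|^{\epsilon_n}\le n^{\epsilon_nj},\qquad\epsilon_n:=1-\tanh(\beta u/C)\to0.$$

Fix $a>1$ and let $2t=a\log n+u$. By (16) and the first inequality in (17),

$$4d(t)^2\le\sum_{j=1}^{n-1}\binom nj\,n^{\epsilon_nj-a\gamma_j}.\tag{21}$$

Let $\delta=1/528$, and fix $s\in(0,1)$ so small that $b:=a(1-e^{-s})/s-1>0$. We split the sum in two.

- If $j>n^{1-\delta}$, then $\binom nj\le(en^\delta)^j$, and $\gamma_j\ge2\delta j$ by (15). The $j$th term of (21) is at most $(e\,n^{\epsilon_n-\delta})^j$.
- If $j\le n^{1-\delta}$, then $(j/n)^{\tanh(\beta s)}\le n^{-\delta\beta s/2}\to0$. By Lemma 9, the $j$th term is at most $n^{-(b-o(1))j}$, uniformly in $j$.

Both geometric sums tend to zero, so $d(t)\to0$ at $t=(a/2+o(1))\log n$.

**Lower bound.** We use Wilson's eigenfunction method [W]. Choose $\phi$ with $L_c\phi=\phi$ and $\sum_x\phi(x)^2=n$. The spectral decomposition and (1) give

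$$e^{-u}\phi(x)^2/n\le P_u(x,x)\le n^{-\tanh(\beta u)},$$

so $\|\phi\|_\infty=n^{o(1)}$.

Let $\eta_t$ be the set of positions of the labels that start in $\{\phi>0\}$, and let $X_t=\sum_{x\in\eta_t}\phi(x)$. Then

$$\mathbb EX_t=\frac{e^{-t}}2\sum_x|\phi(x)|\ge\frac{e^{-t}n}{2\|\phi\|_\infty}=e^{-t}n^{1-o(1)}.$$

Splitting $\phi$ into its positive and negative parts and using (2) for pairs gives $\operatorname{Var}X_t\le n/2$. Letting $t\to\infty$ shows that, at equilibrium, the same statistic has mean zero and variance at most $n/2$.

At $t=\frac a2\log n$ with fixed $a\in(0,1)$, we have $\mathbb EX_t/\sqrt n\to\infty$. Chebyshev's inequality then gives $d(t)\to1$. Together with the upper bound, this proves Theorem 4. ∎
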